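# Local law and bulk universality for random graphs with given degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the uniformly random simple graph on $N$ vertices with prescribed degrees. The degrees, divided by their mean, are assumed to be bounded below and to have a bounded moment of some order greater than one. This includes power laws of every exponent larger than two. If the mean degree is at least $(\log N)^C$ and the maximal degree is at most $N/(\log N)^{C}$, we prove a local law in the bulk down to the scale of the eigenvalue spacing, up to a power of $\log N$. It implies the complete delocalization of the bulk eigenvectors. If the degree conditions hold with a small power of $N$ in place of $(\log N)^C$, we prove that the eigenvalue statistics at every fixed bulk energy are those of the Gaussian Orthogonal Ensemble. The results hold for both the adjacency matrix and the normalized adjacency matrix.

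## 1. Introduction and results

**1.1. Introduction.** Choose a simple graph uniformly among those with degrees $d_1,\dots,d_N$, and denote by $A$ its adjacency matrix and by $d$ its mean degree. Suppose that $d\to\infty$ and $d=o(N)$. Under moment conditions on $w_i:=d_i/d$, Dembo, Lubetzky and Zhang [13] proved that the empirical spectral measure of $d^{-1/2}A$ approaches the free multiplicative convolution of the semicircle law with the law of the $w_i$. The Stieltjes transform $m$ of this convolution is determined by
$$
m=-\frac1N\sum_i\frac1{z+w_ig},\qquad g=-\frac1N\sum_i\frac{w_i}{z+w_ig}. \tag{1.1}
$$

This result counts eigenvalues in intervals that contain a positive fraction of the spectrum. A *local law* would extend it to intervals that contain few eigenvalues, and would bound individual entries of the Green's function. On the scale of single eigenvalues one expects the statistics of the Gaussian Orthogonal Ensemble (GOE). Both questions are mentioned in [13] as lying beyond the hypotheses of that paper. They have been answered for regular graphs, and for several inhomogeneous models with independent edges (see Section 1.4). Here we answer them for a general class of degree sequences, which contains scale-free sequences of infinite variance.

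The main obstacle is the mean of $A$. For a regular graph, $\mathbb EA$ is known by symmetry and essentially affects only the trivial eigenvalue. For general degrees the edge probabilities are not explicit, and their usual approximation $d_id_j/(Nd)$ may be far larger than one. Even a small relative error in them can exceed, in operator norm, the width $\sqrt d$ of the bulk.

Our proof does not compute $\mathbb EA$. We resample the graph by *trades*, in which two vertices redistribute the neighbours that they do not share.

If the two vertices have equal degrees, the difference of their rows is exactly centred. This determines the difference of the corresponding rows of the Green's function. If the degrees are different, the unknown mean only contributes a subspace of small dimension, and the random part of the trade stays away from that subspace. This bounds the operator norm of small submatrices of the Green's function. The two facts together give the local law.

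For universality we must also rule out a single eigenvector, near the given energy, that is essentially a function of the degree. We do so by a Wegner-type estimate, obtained by counting switchings.

*Notation.* The positive constants $c,C$, and those implicit in $O(\cdot)$, depend only on the parameter $\kappa$ in (1.3) unless stated otherwise. The number $N$ is always large. We write $\langle x\rangle:=N^{-1}\sum_ix_i$, and multiply vectors entrywise inside such brackets.

A statement holds *with very high probability* (w.v.h.p.) if, for each fixed $p$, it fails with probability at most $N^{-p}$ for large $N$. It holds *w.v.h.p. on* $\Omega$ if the same bound applies to the event that $\Omega$ occurs and the statement fails. We take union bounds over $N^C$ such statements without comment.

**1.2. Graphs with given degrees.** Let $d_{\max}$ be the largest degree. Our error bounds depend on
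$$
q:=d\wedge\frac N{d_{\max}}. \tag{1.2}
$$
Note that $q\le\sqrt N$. Throughout the paper we fix $\kappa\in(0,1)$ and assume that
$$
\min_iw_i\ge\kappa,\qquad\langle w^{1+\kappa}\rangle\le1/\kappa. \tag{1.3}
$$
This condition becomes weaker as $\kappa$ decreases. It holds, for instance, for the power law $d_i=\lfloor d_0(N/i)^{1/(\beta-1)}\rfloor\wedge d_{\max}$ with any fixed $\beta>2$.

Fix $\alpha\in[0,1]$ and set
$$
H:=d^{-1/2}A,\qquad T:=\operatorname{diag}(T_1,\dots,T_N),\qquad T_i:=w_i^\alpha .
$$
We denote by $\lambda_1,\dots,\lambda_N$ the eigenvalues of $T^{-1/2}HT^{-1/2}$. For $\alpha=0$ they are the rescaled adjacency eigenvalues. For $\alpha=1$ they are $\sqrt d$ times the eigenvalues of the normalized adjacency matrix, or equivalently of the simple random walk. For $z=E+\mathrm i\eta$ in the upper half-plane $\mathbb C_+$, define
$$
G(z):=(H-zT)^{-1},\qquad s(z):=\frac1N\sum_iT_iG_{ii}(z)=\frac1N\sum_i\frac1{\lambda_i-z}.
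$$

The deterministic approximation of $G$ is given by the equations
$$
m_i=-\frac1{zT_i+w_ig},\qquad g=\frac1N\sum_iw_im_i,\qquad m=\frac1N\sum_iT_im_i. \tag{1.4}
$$
These form a quadratic vector equation for $(T_im_i)$. It has a unique solution in $\mathbb C_+^N$, and each $T_im_i$ is the Stieltjes transform of a probability measure [2]. By Lemma 2.2 below, the measure associated with $m$ has the bounded density
$$
\varrho(E):=\frac1\pi\lim_{\eta\downarrow0}\operatorname{Im}m(E+\mathrm i\eta).
$$
For $\alpha=0$ we recover (1.1). For $\alpha=1$, $\varrho$ is the semicircle density. The *bulk* is the set $\{E:\varrho(E)\ge\kappa\}$.

**1.3. Main results.** We begin with the local law.

**Theorem 1.1 (Local law).** *There is a constant $C_0=C_0(\kappa)$ with the following property. Let $L\ge\log N$ and $q\ge L^{C_0}$. Then there is a deterministic set $\mathcal E$ of vertices, with $\sum_{i\in\mathcal E}w_i=O(N/L)$, such that w.v.h.p.*
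$$
\max_{i,j}|G_{ij}|=O(1),\qquad\max_{i\notin\mathcal E}\max_j|G_{ij}-\delta_{ij}m_i|=O(L^{-1}),\qquad|s-m|=O(L^{-1}), \tag{1.5}
$$
*simultaneously for all $z$ in*
$$
\mathbf D:=\{E+\mathrm i\eta:\varrho(E)\ge\kappa,\ L^{C_0}/N\le\eta\le10\}.
$$

The choice $L=\log N$ reaches the optimal scale up to a power of the logarithm. The first estimate in (1.5) has no exceptional set, and in particular it covers the vertices of largest degree.

**Corollary 1.2 (Eigenvector delocalization).** *Let $q\ge(\log N)^{C_0}$. Then w.v.h.p. every real solution of $H\psi=\lambda T\psi$ with $\varrho(\lambda)\ge\kappa$ and $\sum_iT_i\psi_i^2=1$ satisfies $\max_i\psi_i^2=O((\log N)^{C_0}/N)$.*

*Proof.* The spectral decomposition of $G$ gives $\psi_i^2\le\eta\operatorname{Im}G_{ii}(\lambda+\mathrm i\eta)$. Apply (1.5) with $L=\log N$ and $\eta=L^{C_0}/N$. ∎

Let $\mu_1,\dots,\mu_N$ be the eigenvalues of a GOE matrix whose entries have variance $(1+\delta_{ij})/N$. We write $\sum^*$ for a sum over distinct indices $i_1,\dots,i_n$.

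**Theorem 1.3 (Bulk universality).** *Let $q\ge N^\kappa$, and let $E=E_N$ satisfy $\varrho(E)\ge\kappa$. For every $n$ and $\varphi\in C_c^\infty(\mathbb R^n)$, as $N\to\infty$,*
$$
\mathbb E{\sum}^*\varphi\bigl(N\varrho(E)(\lambda_{i_1}-E),\dots,N\varrho(E)(\lambda_{i_n}-E)\bigr)-\mathbb E{\sum}^*\varphi\Bigl(\frac{N\mu_{i_1}}\pi,\dots,\frac{N\mu_{i_n}}\pi\Bigr)\longrightarrow0 .
$$

For the normalized adjacency matrix we can allow much smaller degrees.

**Theorem 1.4.** *Let $\alpha=1$ and suppose that $\log q/\log\log N\to\infty$. For every fixed $E\in(-2,2)$, the point process $\sum_i\delta_{N\pi\varrho(E)(\lambda_i-E)}$ converges in distribution, in the vague topology, to the $\mathrm{Sine}_1$ process of intensity $1/\pi$.*

**Remark 1.5.** The error in (1.5) is a small power of $(q\wedge N\eta)^{-1}$, and we do not expect this power to be optimal. We do not treat the spectral edges, bounded mean degree, or vertices of degree $o(d)$.

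**1.4. Related results.** For general degree sequences, the global law was obtained in [6] when the mean degree is bounded and in [13] when it diverges. The proof in [13] couples the graph to one with independent edges by changing a small fraction of the edges. Such a coupling does not preserve local spectral statistics. We are not aware of an earlier local law or universality theorem for general prescribed degrees.

For regular graphs, the local semicircle law was proved in [5], with a sharper error term than ours. Dense regular graphs are treated in [16], and fixed degree in [18]. Bulk universality was proved for $N^\epsilon\le d\le N^{2/3-\epsilon}$ in [4], for $(\log N)^{24}\ll d\le N^{1/2}$ in [7], and for fixed degree in [17, 21].

For independent entries with a general bounded variance profile, local laws and universality were proved in [3]. The closest result for graphs is due to Adlam and Che [1]. They treat the Chung–Lu model, in which the edges are independent and only the expected degrees are prescribed. They assume a lower bound on the weights, as we do, together with a bounded second moment and $d_{\max}^2\le Nd$. This covers power laws of exponent $\beta>3$, and their universality statement is averaged over the energy. For heavy-tailed weights and bounded mean degree, the eigenvectors near the spectral edges are known to be semilocalized [9].

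Several of our tools come from earlier work. The induction over dyadic scales in Section 2 is that of [5], which also introduced local resampling as a substitute for independence in proofs of local laws. Trades are the moves of the Curveball algorithm [23, 10], and Cook [11] used them to bound the singularity probability of regular digraphs. Lemma 3.1 is a standard switching estimate in the style of [20]; see [15] for sharper versions. Lower bounds on projections of random vectors were used to prove delocalization for independent entries in [14, 22], and Lemma 5.1 adapts this idea. The comparison in Section 7 is of the type used in [8, 4]. Finally, we identify the limiting statistics using the theorems of [19] and [7].

## 2. Preliminaries and the induction on scales

In this section we reduce Theorem 1.1 to a self-improving estimate, Proposition 2.3, which is proved in Sections 3–5.

For use in Section 7, we prove Theorem 1.1 in the presence of a small Gaussian perturbation. Let $B$ be a real symmetric matrix, independent of $A$, whose upper-triangular entries are independent centred Gaussians with
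$$
\mathbb EB_{ij}^2\le N^{-5/3}w_iw_j. \tag{2.1}
$$
The choice $B=0$ is allowed. From now on $G:=(H+B-zT)^{-1}$, and $s$ is defined in terms of this $G$. We set
$$
\Gamma:=\max_{i,j}|G_{ij}|,\qquad h:=\frac1N\sum_iw_iG_{ii}.
$$

By (1.3) we have $\kappa\le T_i\le w_i/\kappa$. Hence $\|G\|\le1/(\kappa\eta)$. The Ward identity takes the form
$$
\operatorname{Im}G=\eta\,G^*TG,\qquad\text{so that}\qquad\sum_j|G_{ij}|^2\le\frac\Gamma{\kappa\eta}. \tag{2.2}
$$
Hölder's inequality and (1.3) give
$$
\langle wx\rangle\le\kappa^{-1}\langle x\rangle^{\kappa/2}\quad\text{for }x\in[0,1]^N,\qquad\quad\frac1N\sum_{i:\,w_i>K}w_i\le\kappa^{-1}K^{-\kappa}. \tag{2.3}
$$

**Lemma 2.1.** *(i) For $a\ge1$ we have $\Gamma(E+\mathrm i\eta/a)\le a\,\Gamma(E+\mathrm i\eta)$ and $\operatorname{Im}h(E+\mathrm i\eta/a)\ge a^{-1}\operatorname{Im}h(E+\mathrm i\eta)$.*

*(ii) Replace $H$ by a real symmetric $H'$ with $r:=\sum_{i,j}|H'_{ij}-H_{ij}|\le1/(2\Gamma)$. Then $\Gamma'\le2\Gamma$ and $\max_{i,j}|G'_{ij}-G_{ij}|\le2r\Gamma^2$.*

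*Proof.* As in [5, Lemma 2.1], (2.2) and Cauchy–Schwarz give $|\partial_\eta G_{ij}|=|(GTG)_{ij}|\le\Gamma/\eta$. Thus $\eta\Gamma$ is nondecreasing. The bound on $h$ holds because $h$ is the Stieltjes transform of a positive measure. For (ii), the resolvent identity gives $|G'_{ij}-G_{ij}|\le r\Gamma\Gamma'$. ∎

Next, we collect the properties of (1.4) that we need. Put $\tau_i:=T_i/w_i\in(0,1/\kappa]$.

**Lemma 2.2.** *We have $|m|\le1/\kappa$, and the limit $\varrho(E)$ exists for every $E$. If $\varrho(E)\ge\kappa$, then $|E|\le1/\kappa$, and the following hold for $|\operatorname{Re}z-E|\le c$ and $0<\operatorname{Im}z\le10$.*

*(i) $\operatorname{Im}g\ge c$, $\operatorname{Im}m\ge c$, and $|m'|\le C$.*

*(ii) If $y\in\mathbb C_+$ satisfies $y=-\langle(y+z\tau)^{-1}\rangle+r$ with $|r|\le c\operatorname{Im}y$, then $|y-g|\le C|r|$.*

*Proof.* Let $a_i:=w_im_i=-(g+z\tau_i)^{-1}$, so that $g=\langle a\rangle$ and $m=\langle\tau a\rangle$. Since $\operatorname{Im}a_i\ge|a_i|^2\operatorname{Im}g$, we have $\langle|a|^2\rangle\le1$. Therefore $|g|\le1$ and $|m|\le1/\kappa$. From $1+g^2+zm=0$ we get $|zm|\le2$, which gives the bound on $|E|$.

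Differentiating gives $g'=\langle a^2(g'+\tau)\rangle$ and $m'=\langle\tau a^2(g'+\tau)\rangle$. Moreover,
$$
\operatorname{Re}(1-\langle a^2\rangle)\ge2\langle(\operatorname{Im}a)^2\rangle\ge2(\operatorname{Im}g)^2 .
$$
Hence $|g'|+|m'|\le C(\operatorname{Im}g)^{-2}$, and $(\operatorname{Im}g)^3$ is Lipschitz on $\mathbb C_+$. As $\operatorname{Im}m\le\kappa^{-1}\operatorname{Im}g$, the limit $\varrho(E)$ exists whether or not $\operatorname{Im}g$ vanishes at $E$.

If $\varrho(E)\ge\kappa$, it follows that $\operatorname{Im}g\ge c$ within distance $c$ of $E$. This extends to $\operatorname{Im}z\le10$ because $\eta\operatorname{Im}g$ is nondecreasing. In this region $|a_i|\ge c$. At least half of the vertices have $w_i\le2$, and hence $\tau_i\ge\kappa/2$. Thus $\operatorname{Im}m\ge\langle\tau|a|^2\rangle\operatorname{Im}g\ge c$, which completes (i).

For (ii), let $b_i:=-(y+z\tau_i)^{-1}$. Then $\langle|b|^2\rangle\le1+|r|/\operatorname{Im}y$ and $(1-\langle ab\rangle)(y-g)=r$. Since $2\operatorname{Re}(a_ib_i)=|a_i|^2+|b_i|^2-|a_i-\bar b_i|^2$ and $|a_i-\bar b_i|\ge\operatorname{Im}a_i$, we find
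$$
2\operatorname{Re}(1-\langle ab\rangle)\ge(\operatorname{Im}g)^2-|r|/\operatorname{Im}y\ge c.\qquad∎
$$

We define $\mathcal E$ as the set of vertices $i$ such that $w_i>L^{1/\kappa}$, or such that at most $\lceil L^4\rceil+1$ vertices have degree $d_i$. There are at most $d_{\max}\le N/q$ distinct degrees. So (2.3) gives $\sum_{i\in\mathcal E}w_i=O(N/L)$ if $C_0$ is large.

**Proposition 2.3.** *Let $c_*>0$ be a constant depending only on $\kappa$, and let $C_0$ be large enough. Assume $L\ge\log N$ and $q\ge L^{C_0}$, and fix $z\in\mathbf D$. Then w.v.h.p. on*
$$
\Omega\equiv\Omega(z):=\{\Gamma\le L,\ \operatorname{Im}h\ge c_*\}
$$
*the estimates (1.5) hold at $z$, and $|h-g|=O(L^{-1})$.*

*Proof of Theorem 1.1.* First let $z\in\mathbf D$ with $\eta\ge5$. Then $\Gamma\le1/\kappa$. If $w_i\le2$, then w.v.h.p. $\|(H+B-zT)e_i\|\le C$, and so $\|Ge_i\|\ge c$. By (2.2), $\operatorname{Im}h\ge c$. We choose $c_*$ below this constant, and so small that $\operatorname{Im}g\ge3c_*$ on $\mathbf D$. Thus $\Omega(z)$ holds w.v.h.p. for $\eta\ge5$.

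Now suppose that $\Omega(E+\mathrm i\eta)$ holds w.v.h.p. By Proposition 2.3, w.v.h.p. $\Gamma\le C$ and $\operatorname{Im}h\ge2c_*$ at this point. By Lemma 2.1(i), $\Omega(E+\mathrm i\eta/2)$ then holds. Every point of $\mathbf D$ is reached in $O(\log N)$ such steps, and the failure probabilities add up. Hence (1.5) holds w.v.h.p. for each fixed $z\in\mathbf D$. All quantities involved are $O(N^2)$-Lipschitz in $z$, so an $N^{-4}$-net of $\mathbf D$ gives the simultaneous statement. ∎

In what follows, $\varepsilon_0$ and $\varepsilon$ stand for deterministic quantities of the form
$$
\varepsilon_0=L^Cq^{-c},\qquad\varepsilon=L^C(q\wedge N\eta)^{-c}. \tag{2.4}
$$
The constants $C,c$ may change from one occurrence to the next, and in Sections 3–5 they do not depend on $C_0$. In particular, $L^C\varepsilon$ and $\varepsilon^c$ are again of the form $\varepsilon$. We choose $C_0$ last, so that each of these finitely many quantities is at most $L^{-1}$.

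## 3. Resampling by trades

**3.1. Edge probabilities.** Let $\mathcal N(v)$ be the set of neighbours of $v$. A *switching* replaces two edges $ij,kl$ on four distinct vertices by two previously absent edges $ik,jl$. It preserves all degrees.

**Lemma 3.1.** *(i) Condition on the presence of a set $F$ of at most $2d_{\max}$ edges. Then a pair $ij\notin F$ is an edge with probability at most $2d_id_j/(Nd)$.*

*(ii) W.v.h.p., $|\mathcal N(v)\cap\mathcal N(v')|\le\varepsilon_0(d_v\wedge d_{v'})$ for all $v\ne v'$.*

*Proof.* Take a graph containing $F$ and $ij$. We may switch $ij$ with any oriented edge $kl$ outside $F$ such that $k\notin\mathcal N(i)\cup\{i\}$ and $l\notin\mathcal N(j)\cup\{j\}$. By (2.3), there are at least $Nd(1-Cq^{-\kappa/2})\ge Nd/2$ such edges. The resulting graph contains $F$, and each graph arises in at most $d_id_j$ ways. This proves (i).

For (ii), condition on the edges at $v$. By (i), for $p\le d_{\max}$ the expected number of $p$-subsets of $\mathcal N(v)\cap\mathcal N(v')$ is at most $\mu^p/p!$, where
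$$
\mu:=\frac{2d_{v'}}N\sum_{u\in\mathcal N(v)}w_u\le Cq^{-\kappa/2}d_{v'} .
$$
For $p:=\lceil\mathrm e^2\mu+L^2\rceil\le\varepsilon_0d_{v'}$, this expectation is at most $\mathrm e^{-L^2}$. The roles of $v$ and $v'$ can be exchanged. ∎

**3.2. Trades.** A *pairing* is a deterministic list of $k\le L^5$ disjoint pairs of vertices $(v_r,v_r')$. Given a pairing, let $S_r$ be the set of unpaired vertices adjacent to $v_r$ but not to $v_r'$. Define $S_r'$ symmetrically, and put $U_r:=S_r\cup S_r'$.

Let $\mathcal F$ be the $\sigma$-algebra generated by $B$, the edges among paired vertices, the edges among unpaired vertices, and the sums $A_{v_ru}+A_{v_r'u}$ for unpaired $u$. It determines $U_r$ and $|S_r|$. Each choice of subsets $S_r\subset U_r$ of the right sizes yields exactly one graph with the prescribed degrees. Therefore, *conditioned on $\mathcal F$, the $S_r$ are independent uniform subsets of $U_r$ of given sizes.*

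By Lemma 3.1(ii), w.v.h.p.
$$
|S_r|=d_{v_r}(1+O(\varepsilon_0)),\qquad|S_r'|=d_{v_r'}(1+O(\varepsilon_0)). \tag{3.1}
$$
This event is $\mathcal F$-measurable, and we assume it whenever we condition on $\mathcal F$. We set
$$
f_r:=e_{v_r}-e_{v_r'},\qquad\theta_r:=\frac{|S_r|}{|U_r|},\qquad X_r:=\frac{\mathbf 1_{S_r}-\theta_r\mathbf 1_{U_r}}{\sqrt d},
$$
and
$$
\sigma_r:=\frac{\theta_r(1-\theta_r)|U_r|}d=\frac{w_{v_r}w_{v_r'}}{w_{v_r}+w_{v_r'}}\,(1+O(\varepsilon_0)). \tag{3.2}
$$
Let $F$ and $X$ be the $N\times k$ matrices with columns $f_r$ and $X_r$.

Let $\tilde A$ be a copy of $A$ that is conditionally independent of $A$ given $\mathcal F$. A tilde marks objects computed from $\tilde A$. Then
$$
H-\tilde H=FY^\top+YF^\top,\qquad Y:=X-\tilde X. \tag{3.3}
$$

**Remark 3.2.** For any event $\Xi$ determined by $(A,B)$,
$$
\mathbb P(\Xi)^2\le\mathbb E\bigl[\mathbb P(\Xi\mid\mathcal F)^2\bigr]=\mathbb P(\Xi\cap\tilde\Xi).
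$$
So a statement about $(A,B)$ holds w.v.h.p. on $\Omega$ as soon as it holds w.v.h.p. on $\Omega\cap\tilde\Omega$. The same is true for resampling with respect to any other $\sigma$-algebra.

**3.3. Averages over neighbourhoods.** The next lemma says that every neighbourhood behaves like a degree-biased sample, even for test functions that depend on the graph.

**Lemma 3.3.** *Let $\phi_1,\dots,\phi_N$ be functions of $(A,B)$, and let $\Xi$ be an event determined by $(A,B)$. Suppose that on $\Xi$ we have $|\phi_u|\le L^C$, and that any sequence of at most $d^{1/4}$ switchings changes $\phi_u$ by at most $L^Cd^{-1/4}$. Then, w.v.h.p. on $\Xi$,*
$$
\frac1{d_v}\sum_{u\in\mathcal N(v)}\phi_u=\langle w\phi\rangle+O(\varepsilon_0)\qquad\text{for all }v. \tag{3.4}
$$

*Proof.* Denote the left-hand side by $\bar\phi(v)$. The average of $\bar\phi(v')$ with weights $d_{v'}/(Nd)$ is exactly $\langle w\phi\rangle$. It therefore suffices to show that $\bar\phi(v)-\bar\phi(v')=O(\varepsilon_0)$ for all $v\ne v'$.

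Consider the pairing $(v,v')$, condition on $\mathcal F$, and let $p:=\lfloor d^{1/4}\rfloor$. Sample $a_1,\dots,a_p$ from $S$ and $b_1,\dots,b_p$ from $S'$, uniformly without replacement, and set
$$
\Sigma:=\frac1p\sum_{j=1}^p(\phi_{a_j}-\phi_{b_j}).
$$
By Hoeffding's inequality and (3.1), w.v.h.p. on $\Xi$ we have $\Sigma=\bar\phi(v)-\bar\phi(v')+O(\varepsilon_0)$.

The triple $(A,a,b)$ is uniformly distributed. For each $j$, consider the involution that switches $va_j,v'b_j$ to $vb_j,v'a_j$ and exchanges $a_j$ with $b_j$. These involutions commute, and their orbits have $2^p$ points. Condition on an orbit that meets $\Xi$, and fix a point of the intersection. On this orbit,
$$
\Sigma=\frac1p\sum_j\pm c_j+O(L^Cd^{-1/4}),
$$
where $c_j=O(L^C)$ is the value of $\phi_{a_j}-\phi_{b_j}$ at the fixed point, and the signs are independent and uniform. A second application of Hoeffding's inequality gives $\Sigma=O(\varepsilon_0)$ w.v.h.p. ∎

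## 4. Concentration

Fix a pairing with $w_{v_r'}\le L^C$ for all $r$. The vertices $v_r$ are arbitrary. By (3.2), $\kappa/3\le\sigma_r\le L^C$. We call $b\in\mathbb C^N$ *diffuse* if
$$
\|b\|_\infty\le L^C,\qquad\frac1{|U_r|}\sum_{u\in U_r}|b_u|^2\le\varepsilon\quad\text{for all }r.
$$

**Lemma 4.1.** *Condition on $\mathcal F$. Let $b$ be a deterministic diffuse vector, and let $P$ be a deterministic symmetric matrix with diffuse columns. Then w.v.h.p.*
$$
b^\top X_r=O(\varepsilon),\qquad X_r^\top PX_{r'}=\delta_{rr'}\,\frac{\sigma_r}{|U_r|}\sum_{u\in U_r}P_{uu}+O(\varepsilon).
$$

*Proof.* The law of $S_r$ is obtained by including each element of $U_r$ independently with probability $\theta_r$, and conditioning on the size being $\theta_r|U_r|$. This is the most likely size, so it has probability at least $1/(N+1)$. Each claim involves at most two of the sets $S_r$. We may therefore assume that the entries of $X$ are independent.

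The sum $b^\top X_r$ then has centred terms of size at most $L^Cd^{-1/2}$, and variance at most $\sigma_r\varepsilon$. Bernstein's inequality gives the first claim. In particular, all entries of $PX_{r'}$ are $O(\varepsilon)$, so this vector is diffuse. For $r\ne r'$ it is independent of $X_r$, and the second claim follows from the first.

For $r=r'$, Bernstein's inequality shows that $\sum_uP_{uu}X_r(u)^2$ is within $O(\varepsilon)$ of its mean, which is the asserted main term. For the off-diagonal part we use the decoupling inequality of [12]. If $\xi$ has independent entries and $\xi'$ is an independent copy, it states that
$$
\mathbb P\Bigl(\Bigl|\sum_{u\ne u'}P_{uu'}\xi_u\xi_{u'}\Bigr|\ge x\Bigr)\le C\,\mathbb P\Bigl(C\Bigl|\sum_{u\ne u'}P_{uu'}\xi_u\xi'_{u'}\Bigr|\ge x\Bigr).
$$
The right-hand side is estimated as in the case $r\ne r'$. ∎

**Lemma 4.2.** *Fix $z\in\mathbf D$. W.v.h.p. on $\Omega$, the columns of $G$ are diffuse and $|U_r|^{-1}\sum_{u\in U_r}G_{uu}=h+O(\varepsilon)$.*

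*Proof.* By Lemma 2.1(ii), Lemma 3.3 applies to $\phi_u=G_{uu}$ and to $\phi_u=|G_{ux}|^2$. In the first case $\langle w\phi\rangle=h$. In the second, $\langle w\phi\rangle\le\varepsilon$ by (2.2) and (2.3). By (3.1), the average of $\phi$ over $U_r$ is a convex combination of its averages over $\mathcal N(v_r)$ and $\mathcal N(v_r')$, up to an error $O(\varepsilon_0)$. ∎

We end this section by showing that $B$ can be dropped from the identity $(H+B-zT)G=1$. Call a vertex $v$ *light* if $w_v\le q^{1/10}$.

**Lemma 4.3.** *Let $\eta\ge L^{-C}/N$ and let $v$ be light. W.v.h.p. on $\{\Gamma\le L^C\}$, for all $x$,*
$$
(HG)_{vx}=\delta_{vx}+zT_vG_{vx}+O(\varepsilon_0). \tag{4.1}
$$

*Proof.* We have to bound $(BG)_{vx}$. Let $b$ be the $v$-th column of $B$ with its diagonal entry halved, and put $\omega^2:=N^{-2/3}w_v$. By (2.1), w.v.h.p. $\|b\|\le L\omega$, and $|b^\top a|\le L\omega\|a\|_\infty$ for any given $a$ independent of $b$.

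In this proof only, a tilde refers to replacing $b$ by an independent copy. By Remark 3.2 we may assume that $\tilde\Gamma\le L^C$ as well. With $y:=b-\tilde b$, the resolvent identity gives
$$
b^\top Ge_x=b^\top\tilde Ge_x-(b^\top\tilde Ge_v)(y^\top Ge_x)-(b^\top\tilde Gy)\,G_{vx}.
$$
All entries of $\tilde Gb$ are $O(L^C\omega)$. Moreover $\|y\|\le2L\omega$, and $\|Ge_x\|\le L^C\sqrt N$ by (2.2). Hence
$$
(BG)_{vx}=O\bigl(L^C(\omega+\omega^2\sqrt N)\bigr).
$$
Since $w_v\le N^{1/20}$, this is $O(L^CN^{-1/10})$. ∎

## 5. Self-consistent equation

In this section we fix $z\in\mathbf D$ and prove Proposition 2.3. All estimates hold w.v.h.p. on $\Omega$. By Remark 3.2, we may also assume $\tilde\Omega$ whenever we resample.

**5.1. Vertices of arbitrary degrees.** The first estimate uses no information about the conditional mean of the resampled rows.

**Lemma 5.1.** *For any pairing with $w_{v_r'}\le L^C$ we have $\|F^\top GF\|=O(1)$.*

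*Proof.* Let $R:=\sqrt\eta\,T^{1/2}\tilde G$, so that $R^*R=\operatorname{Im}\tilde G$. Let $\Pi$ be the orthogonal projection onto the span of the columns of $RF$ and $R\tilde X$. Its rank is at most $2k$. Conditioned on $\mathcal F$, both $R$ and $\Pi$ are independent of $X$. We claim that
$$
\|(1-\Pi)RXa\|^2\ge c\|a\|^2\qquad\text{for all }a\in\mathbb C^k. \tag{5.1}
$$

By Lemmas 4.1 and 4.2, the entries of $X^\top(\operatorname{Im}\tilde G)X$ are $\delta_{rr'}\sigma_r\operatorname{Im}\tilde h+O(\varepsilon)$. As $k\le L^5$, this gives $\|RXa\|^2\ge(\kappa c_*/3-\varepsilon)\|a\|^2$.

Next, let $\chi$ belong to an orthonormal basis of the range of $\Pi$, and set $b_u:=\chi^*Re_u$. Then $|b_u|^2\le\operatorname{Im}\tilde G_{uu}\le L$, and
$$
\sum_{u\in U_r}|b_u|^2\le\bigl\|(\operatorname{Im}\tilde G)_{U_rU_r}\bigr\|\le\Bigl(\sum_{u,u'\in U_r}|\tilde G_{uu'}|^2\Bigr)^{1/2}\le\varepsilon|U_r| .
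$$
So $b$ is diffuse, and $\chi^*RX_r=O(\varepsilon)$ by Lemma 4.1. Hence $\|\Pi RX\|=O(\varepsilon)$, and (5.1) follows.

Now take any $y\in\mathbb C^k$, and put $\psi:=GFy$ and $a:=F^\top\psi$. By (3.3),
$$
\psi=\tilde GF(y-Y^\top\psi)+\tilde G\tilde Xa-\tilde GXa .
$$
Applying $(1-\Pi)\sqrt\eta\,T^{1/2}$ removes the first two terms. By (5.1) and (2.2),
$$
c\|a\|^2\le\eta\,\psi^*T\psi=\operatorname{Im}(y^*a)\le\|y\|\,\|a\| .
$$
Since $a=F^\top GFy$, the lemma follows. ∎

**Corollary 5.2.** *For any deterministic set $I$ of $k\le L^5$ vertices, $\|G_{II}\|=O(L)$.*

*Proof.* Let $x_1,\dots,x_p$ be the vertices outside $I$ of weight at most $2$, so that $p\ge N/3$. For integers $1\le a\le p/2$ and $1\le b\le p/(2k)$, pair $I$ with $I':=\{x_{a+rb}:1\le r\le k\}$. Lemma 5.1 holds for all these pairings at once.

There are at least $cN^2/k$ choices of $(a,b)$. For $r\ne r'$ the map $(a,b)\mapsto(a+rb,a+r'b)$ is injective. By (2.2), the average over $(a,b)$ of
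$$
\sum_{x\ne x'\in I'}|G_{xx'}|^2+\sum_{i\in I}\sum_{x\in I'}|G_{ix}|^2
$$
is therefore $O(k^3L/(N\eta))$, which is at most $1$. For some choice of $I'$ we thus have $\|G_{II'}\|\le1$ and $\|G_{I'I'}\|\le L+1$. Now use $G_{II}=F^\top GF+G_{II'}+G_{I'I}-G_{I'I'}$. ∎

**5.2. Vertices of equal degree.** When the degrees agree, the upper bound can be replaced by an equation.

**Lemma 5.3.** *Let $v\ne v'$ satisfy $w_v=w_{v'}\le L^{1/\kappa}$. Then, for all $x$,*
$$
G_{vx}-G_{v'x}=-\frac{\delta_{vx}-\delta_{v'x}}{zT_v+w_vh}+O(\varepsilon). \tag{5.2}
$$

*Proof.* We use the pairing $(v,v')$ and drop the index $r$. Here $\theta=1/2$ and $\sigma=w_v/2+O(\varepsilon)$, and
$$
Hf=2X-d^{-1/2}A_{vv'}f .
$$
Both vertices are light, so (4.1) gives
$$
2X^\top Ge_x=f_x+zT_v\,f^\top Ge_x+O(\varepsilon). \tag{5.3}
$$
The same identity holds with tildes. Since $f$ vanishes on $U$, it shows, together with Lemma 4.2, that $\tilde G\tilde X$ is diffuse.

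By (3.3) and the resolvent identity,
$$
X^\top Ge_x=X^\top\tilde Ge_x-(X^\top\tilde Gf)(Y^\top Ge_x)-(X^\top\tilde GY)(f^\top Ge_x). \tag{5.4}
$$
Condition on $\mathcal F$ and $\tilde A$. Lemmas 4.1 and 4.2 show that $X^\top\tilde Ge_x$, $X^\top\tilde Gf$ and $X^\top\tilde G\tilde X$ are $O(\varepsilon)$, and that $X^\top\tilde GX=w_v\tilde h/2+O(\varepsilon)$. Exchanging the two copies gives $\tilde X^\top Ge_x=O(\varepsilon)$. Hence $Y^\top Ge_x=O(L^C)$ by (5.3). Combining (5.3) and (5.4), we obtain
$$
f_x+(zT_v+w_v\tilde h)\,f^\top Ge_x=O(\varepsilon).
$$

Finally, $G-\tilde G$ has rank at most two, so $\sum_u|G_{uu}-\tilde G_{uu}|\le4/(\kappa\eta)$. By (2.3), $\tilde h=h+O(\varepsilon)$. As $|zT_v+w_vh|\ge\kappa c_*$, the claim follows. ∎

**5.3. Proof of Proposition 2.3.** Let $v\notin\mathcal E$ and let $x$ be any vertex. Choose a set $I$ of $\lceil L^4\rceil$ vertices of degree $d_v$, containing neither $v$ nor $x$. Corollary 5.2, applied to $I\cup\{x\}$, gives
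$$
\frac1{|I|}\sum_{v'\in I}G_{v'x}=O(L|I|^{-1/2})=O(L^{-1}).
$$
Averaging (5.2) over $v'\in I$ therefore yields
$$
G_{vx}=-\frac{\delta_{vx}}{zT_v+w_vh}+O(L^{-1})\qquad(v\notin\mathcal E). \tag{5.5}
$$

In particular, every entry with an index outside $\mathcal E$ is $O(1)$. Given $i,j\in\mathcal E$, pair them with vertices $i',j'\notin\mathcal E$, using a single pair if $i=j$. By Lemma 5.1, $G_{ij}-G_{ij'}-G_{i'j}+G_{i'j'}=O(1)$. Hence $\Gamma=O(1)$.

Now sum (5.5), for $x=v$, with weights $w_v/N$. The vertices in $\mathcal E$ contribute $O(L^{-1})$ to either side, so
$$
h=-\langle(h+z\tau)^{-1}\rangle+O(L^{-1}).
$$
Lemma 2.2(ii) gives $h=g+O(L^{-1})$. Inserting this into (5.5) proves the second estimate of (1.5). The third follows by summing with weights $T_v/N\le w_v/(\kappa N)$. ∎

## 6. Integration by parts

We now show that, on the scale of single eigenvalues, $H$ obeys the integration by parts formula of a Gaussian matrix with variances $w_iw_j/N$.

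Fix $E$ with $\varrho(E)\ge\kappa$, and an integer $n$. From now on constants may depend on $n$ and on $C_0$. We assume that $\log N\le L\le q^\nu$, where $\nu=\nu(\kappa,n)>0$ is so small that every $\varepsilon_0$ below is at most a negative power of $q$. Spectral parameters are taken from
$$
\mathbf Z:=\{z\in\mathbb C:|z-E|\le L^2/N,\ |\operatorname{Im}z|\ge L^{-2}/N\},
$$
with $G(\bar z)=\overline{G(z)}$. Let $\partial_{uv}$ be the derivative with respect to $H$ in the direction $\Delta_{uv}:=e_ue_v^\top+e_ve_u^\top$.

**Proposition 6.1.** *Let $z,z_1,\dots,z_n\in\mathbf Z$, and let $\Theta$ be a polynomial in $s(z_1),\dots,s(z_n)$ of degree at most $n$, with bounded coefficients. Then*
$$
\mathbb E\bigl[(1+zs(z))\Theta\bigr]=\frac1{N^2}\sum_{u,v}w_uw_v\,\mathbb E\,\partial_{uv}\bigl(G_{uv}(z)\Theta\bigr)+O(\varepsilon_0). \tag{6.1}
$$

**6.1. A priori bounds.** By Lemma 2.2(i), the energies near $E$ lie in the bulk for a smaller value of $\kappa$. Theorem 1.1, with parameter $\log N$, and Lemma 2.1(i) show that w.v.h.p. $\Gamma\le L^C$ within distance $L^{-2}/(2N)$ of $\mathbf Z$. By a net argument, (4.1) holds simultaneously on this set. The quantities whose expectations we take are bounded by $N^C$, so the exceptional events can be ignored.

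Put $Q:=N^{-1}\partial_zG=N^{-1}GTG$. Then $|Q_{xy}|\le\Gamma/(N|\operatorname{Im}z|)\le L^C$, and
$$
\partial_{uv}s=-2Q_{uv},\qquad\partial_{uv}G=-G\Delta_{uv}G,\qquad\partial_{uv}Q=-G\Delta_{uv}Q-Q\Delta_{uv}G. \tag{6.2}
$$
An *observable* is a polynomial, with bounded degree, coefficients and number of terms, in values of $s$, $G_{xy}$ and $Q_{xy}$ at points of $\mathbf Z$. Derivatives of observables are observables. All observables are $O(L^C)$, and by Lemma 2.1(ii) this persists when the entries of $H$ are changed by a total amount $O(d^{-1/4})$. Thus Lemma 3.3 applies to observables, and the remainder in their first-order Taylor expansion along a switching is $O(L^C/d)$.

Let $v$ be light. By (4.1), the average of $G_{ax}$ over $a\in\mathcal N(v)$ equals $\sqrt d\,(HG)_{vx}/d_v=O(L^Cd^{-1/2})$. By Cauchy's formula, the same bound holds for $Q_{ax}$. It follows from (6.2) that, for any observable $\Psi$ and any $x$,
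$$
\frac1{d_v}\sum_{a\in\mathcal N(v)}\partial_{xa}\Psi=O(\varepsilon_0). \tag{6.3}
$$

We group the light vertices by degree, using consecutive intervals of length $\sqrt d\,q^{-1/8}$. A group with at least $\sqrt N\,q^{1/8}$ vertices is called a *bin*. There are at most $2\sqrt d\,q^{1/10+1/8}$ groups, and $d\le N/q$. So the light vertices outside the bins have total weight at most $2Nq^{-1/20}$. With (2.3), this gives
$$
\sum_{v\text{ in no bin}}w_v\le N\varepsilon_0. \tag{6.4}
$$
On a bin $J$, the numbers $w_v$ and $T_v$ equal constants $w_J$ and $T_J$ up to a factor $1+O(d^{-1/2})$. We set
$$
\mathbf p:=\mathbf 1_J/|J|,\qquad\gamma:=\mathbf p^\top G\,\mathbf p .
$$

**6.2. A Wegner estimate.** The following bound controls the averages of eigenvectors over a bin at a fixed energy.

**Lemma 6.2.** *For every bin $J$ and every $z\in\mathbf Z$ we have $\mathbb E|\gamma|^{1/2}=O(\varepsilon_0)$.*

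*Proof.* We may take $z\in\mathbb C_+$. Call a tuple $\xi=(i,j,k,l)$ of distinct light vertices *admissible* if $ij,kl$ are edges and $ik,jl$ are not. Let $A^\xi$ be the result of the corresponding switching. Let $\mathcal S_+$ be the set of admissible tuples with $i,k\in J$, and let $\mathcal S_-$ be the set of those with $i,j\in J$. Put $V:=\sum_{i\in J}d_i$, so that $|\mathcal S_+|\le V^2$.

The involution $(A,(i,j,k,l))\mapsto(A^\xi,(i,k,j,l))$ exchanges $\mathcal S_+$ and $\mathcal S_-$. So for any function $\Psi$,
$$
\mathbb E\sum_{\xi\in\mathcal S_+}\bigl(\Psi(A^\xi)-\Psi(A)\bigr)=\mathbb E[Z\Psi],\qquad Z:=|\mathcal S_-|-|\mathcal S_+|. \tag{6.5}
$$

A given pair of vertices occurs as $ij$ or $kl$ in at most $4Nd$ admissible tuples. It occurs as $ik$ or $jl$ in at most $4(q^{1/10}d)^2\le4Nd$ of them. Hence one switching changes $Z$ by $O(Nd)$. Taking $\Psi=Z$ in (6.5) gives $\mathbb EZ^2\le CNdV^2$. Since $V\ge\kappa d|J|$, we conclude that
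$$
\sqrt d\,V^{-2}\,\mathbb E|Z|\le Cq^{-1/8}.
$$

Now take $\Psi:=(\gamma+\mathrm i\omega)^{-1/2}$ with $\omega\in[N^{-1},1]$. As $\operatorname{Im}\gamma>0$, this function and its first two derivatives are $O(L^C\omega^{-5/2})$. Expanding (6.5), we get
$$
\frac1{V^2}\,\mathbb E\sum_{\xi\in\mathcal S_+}(\partial_{ik}+\partial_{jl}-\partial_{ij}-\partial_{kl})\Psi=O(\varepsilon_0\omega^{-5/2}). \tag{6.6}
$$

There are exactly $V^2$ tuples with $i,k\in J$, $j\in\mathcal N(i)$ and $l\in\mathcal N(k)$. We claim that the expected fraction of inadmissible ones is $O(\varepsilon_0)$. By Lemma 3.1(i) and (2.3), this is true of the tuples in which $j$ or $l$ is not light, and of those in which $i$ and $k$ are equal or adjacent. In the remaining tuples $j\ne k$ and $l\ne i$. For given $i,j,k$, at most $\varepsilon_0d_k$ choices of $l$ are then equal or adjacent to $j$, by Lemma 3.1(ii). This proves the claim.

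We may therefore extend the sum in (6.6) to all $V^2$ tuples. By (6.3), applied to the entries of $G$, the three terms that contain $j$ or $l$ contribute $O(\varepsilon_0\omega^{-5/2})$. The average of $\partial_{ik}\gamma$ over $i,k\in J$ is $-2\gamma^2$. Writing $\zeta:=\gamma+\mathrm i\omega$, we arrive at
$$
\mathbb E\bigl[\gamma^2\zeta^{-3/2}\bigr]=O(\varepsilon_0\omega^{-5/2}).
$$
Since $|\zeta|\ge\omega$, we have $\gamma^2\zeta^{-3/2}=\zeta^{1/2}+O(\omega^{1/2})$. Moreover $|\gamma|\le|\zeta|$, and $\zeta^{1/2}$ lies in the first quadrant. Hence
$$
\mathbb E|\gamma|^{1/2}\le\sqrt2\,\bigl|\mathbb E\zeta^{1/2}\bigr|=O(\omega^{1/2}+\varepsilon_0\omega^{-5/2}).
$$
The choice $\omega=\varepsilon_0^{1/3}$ completes the proof. ∎

**6.3. Proof of Proposition 6.1.** We first integrate by parts in the difference of two rows.

**Lemma 6.3.** *Let $v,v'$ belong to the same bin, and let $\Psi_1,\dots,\Psi_N$ be observables. Then*
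$$
\mathbb E\sum_u(H_{vu}-H_{v'u})\Psi_u=\frac{w_v}N\sum_uw_u\,\mathbb E(\partial_{vu}-\partial_{v'u})\Psi_u+O(w_v\varepsilon_0).
$$

*Proof.* We may assume that $v\ne v'$, and use the pairing $(v,v')$. Given $A$, choose $a\in S$ and $b\in S'$ independently and uniformly. Since $|S|-|S'|=d_v-d_{v'}=O(\sqrt d\,q^{-1/8})$, the left-hand side equals
$$
d^{-1/2}\,\mathbb E\bigl[|S'|\,(\Psi_a(A)-\Psi_b(A))\bigr]+O(\varepsilon_0).
$$

Let $A'$ be obtained by switching $va,v'b$ to $vb,v'a$. Conditioned on $\mathcal F$, the triples $(A,a,b)$ and $(A',b,a)$ have the same law. So we may replace $\Psi_a(A)$ by $\Psi_b(A')$. By Taylor expansion and (3.1), the expression becomes
$$
w_v\,\mathbb E(\partial_{vb}-\partial_{v'b}+\partial_{v'a}-\partial_{va})\Psi_b+O(w_v\varepsilon_0).
$$
Again by (3.1), we may let $a$ be uniform on $\mathcal N(v)$ and $b$ uniform on $\mathcal N(v')$. The terms that contain $a$ are negligible by (6.3). To the others we apply Lemma 3.3 with $\phi_u=(\partial_{vu}-\partial_{v'u})\Psi_u$. ∎

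*Proof of Proposition 6.1.* Apply Lemma 6.3 with $\Psi_u=G_{uv}\Theta$, evaluate the left-hand side by (4.1), and average over $v,v'\in J$. With $\partial_{\mathbf pu}:=\sum_v\mathbf p_v\partial_{vu}$, this gives
$$
\begin{aligned}
&\frac1{|J|}\sum_{v\in J}\mathbb E\Bigl[(1+zT_vG_{vv})\Theta-\frac{w_v}N\sum_uw_u\,\partial_{uv}(G_{uv}\Theta)\Bigr]\\
&\qquad=\mathbb E\bigl[(|J|^{-1}+zT_J\gamma)\Theta\bigr]-\frac{w_J}N\sum_uw_u\,\mathbb E\,\partial_{\mathbf pu}\bigl((G\mathbf p)_u\Theta\bigr)+O(w_J\varepsilon_0).
\end{aligned} \tag{6.7}
$$
By (6.2),
$$
\partial_{\mathbf pu}(G\mathbf p)_u=-(G\mathbf p)_u^2-G_{uu}\gamma,\qquad\partial_{\mathbf pu}s=-2(Q\mathbf p)_u .
$$
At each point of $\mathbf Z$, the Ward identity and Cauchy–Schwarz give
$$
|\gamma|+\langle|G\mathbf p|^2\rangle+\|Q\mathbf p\|_\infty\le L^C|\gamma|^{1/2}.
$$
By Lemma 6.2, these three quantities have expectation $O(\varepsilon_0)$. So does $\langle w|G\mathbf p|^2\rangle$, by (2.3) and Jensen's inequality. Thus the right-hand side of (6.7) is $O(w_J\varepsilon_0)$. We multiply by $|J|/N$ and sum over the bins. By (6.4), the remaining vertices contribute $O(\varepsilon_0)$, and (6.1) follows. ∎

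## 7. Universality

**7.1. Proof of Theorem 1.3.** We use the following result of Landon, Sosoe and Yau.

**Theorem 7.1** ([19, Theorem 2.2]). *Fix $a>0$. Let $N^{a-1}\le\eta_*\le N^{-a}$, $r\le N^{-a}$ and $N^a\eta_*\le t\le N^{-a}r^2$. Let $V$ be a deterministic real symmetric matrix with $\|V\|\le N^C$, whose empirical Stieltjes transform satisfies $c\le\operatorname{Im}s_V(x+\mathrm i\eta)\le C$ for $|x|\le r$ and $\eta_*\le\eta\le10$. Let $m_t(z)$ be the unique solution in $\mathbb C_+$ of $m_t=s_V(z+tm_t)$, and let $\varrho_t$ be the associated density.*

*Then the correlation functions of $V+\sqrt t\,W^{\mathrm{GOE}}$ at energy $0$, rescaled by $N\varrho_t(0)$ and tested against any $\varphi\in C_c^\infty$, differ by $o(1)$ from those of the GOE at energy $0$, rescaled by $N/\pi$.*

Since the theorem applies to every sequence $V=V_N$, its error is uniform over all $V$ that satisfy the hypotheses with given constants.

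Let $L:=q^\nu$ with $\nu$ small enough, so that $L\ge N^{\kappa\nu}$. Let $W$ be a symmetric matrix, independent of $A$, with independent centred Gaussian upper-triangular entries of variance $(1+\delta_{ij})w_iw_j/N$. For $0\le t\le L/N$, the matrix $B=\sqrt t\,W$ satisfies (2.1). We denote the corresponding $s$ by $s_t$, and put $E_t:=E(1+t/2)$.

*Step 1: comparison of Stieltjes transforms.* Let $z_j:=E+(x_j\pm\mathrm i/L)/N$ with bounded $x_j\in\mathbb R$ and arbitrary signs. Set $z_j(t):=z_j+tE/2$ and
$$
\Phi:=\prod_{j=1}^ns_t(z_j(t)).
$$
Write $\Phi_j$ for the same product without its $j$-th factor. Gaussian integration by parts and (6.2) give
$$
\frac{\mathrm d}{\mathrm dt}\mathbb E\Phi=\sum_j\mathbb E\Bigl[-\frac1{2N}\sum_{u,v}w_uw_v\,\partial_{uv}\bigl(Q_{uv}(z_j(t))\Phi_j\bigr)+\frac E2\,s_t'(z_j(t))\,\Phi_j\Bigr].
$$

We apply $N^{-1}\partial_z$ to (6.1), with $\Theta=\Phi_j$ held fixed, using Cauchy's formula on the circle of radius $1/(2NL)$ around $z_j(t)$. This yields
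$$
\frac1N\sum_{u,v}w_uw_v\,\mathbb E\,\partial_{uv}\bigl(Q_{uv}(z_j(t))\Phi_j\bigr)=E\,\mathbb E\bigl[s_t'(z_j(t))\Phi_j\bigr]+O(N\varepsilon_0),
$$
where we used that $s_t$ and $(z_j(t)-E)s_t'$ are $O(L^C)$. The main terms cancel, and $\frac{\mathrm d}{\mathrm dt}\mathbb E\Phi=O(N\varepsilon_0)$. Hence $\mathbb E\Phi$ changes by $O(\varepsilon_0)=o(1)$ between $t=0$ and $t=L/N$.

*Step 2: comparison of correlation functions.* Let $\varphi_L$ be the convolution of $\varphi$, in each variable, with the Poisson kernel of width $1/L$. Then $|\varphi_L(x)-\varphi(x)|\le C_\varphi L^{-1}\prod_j(1+x_j^2)^{-1}$. Let $y_i:=N(\lambda_i(t)-E_t)$, where $\lambda_i(t)$ are the eigenvalues at time $t$. Summing over all indices, we get
$$
\sum_{i_1,\dots,i_n}\varphi(y_{i_1},\dots,y_{i_n})=\int\varphi(x)\prod_j\frac1\pi\operatorname{Im}s_t\Bigl(E_t+\frac{x_j+\mathrm i/L}N\Bigr)\mathrm dx+O_\varphi\Bigl(\frac{(\operatorname{Im}s_t(E_t+\mathrm i/N))^n}L\Bigr).
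$$

By Theorem 1.1 and Lemma 2.1(i), w.v.h.p. $\operatorname{Im}s_t(E_t+\mathrm i/N)\le(\log N)^C$. So the error term has expectation $o(1)$. By Step 1, the expectation of the left-hand side changes by $o(1)$ between $t=0$ and $t=L/N$. By inclusion–exclusion, the same holds for sums over distinct indices. These estimates are uniform under dilation of $\varphi$ by $\varrho(E)\in[\kappa,1/\kappa]$.

*Step 3: the GOE component.* Let $t:=L/N$ and $t':=\kappa^2t$. Since $w_i\ge\kappa T_i$, we have the equality in law
$$
T^{-1/2}(H+\sqrt t\,W)T^{-1/2}-E_t\;\overset{\mathrm d}=\;V+\sqrt{t'}\,W^{\mathrm{GOE}},\qquad V:=T^{-1/2}(H+B)T^{-1/2}-E_t .
$$
Here $B$ has variances $t(1+\delta_{ij})(w_iw_j-\kappa^2T_iT_j)/N$, and so it satisfies (2.1). By Theorem 1.1, with parameter $\log N$, and Lemma 2.2, w.v.h.p. $V$ satisfies the hypotheses of Theorem 7.1 with $\eta_*=\sqrt L/N$, $r=N^{-1/4}$ and time $t'$.

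It remains to identify the density. Consider the closed disc of radius $(\log N)^{-1/2}$ around $m(E+\mathrm i0)$. For $0<\eta\le t'$, the map $y\mapsto s_V(\mathrm i\eta+t'y)$ sends this disc into itself, again by Theorem 1.1 and Lemma 2.2. It has a fixed point there, which by uniqueness is $m_{t'}(\mathrm i\eta)$. Hence $\varrho_{t'}(0)=\varrho(E)+o(1)$.

Dilating $\varphi$ by a factor $1+o(1)$ changes it by at most $o(1)$ times a fixed smooth bump function. The statistic of that bump function has bounded expectation, by Theorem 7.1. We may thus replace $\varrho_{t'}(0)$ by $\varrho(E)$. Applying Theorem 7.1 conditionally on $V$, and then Step 2, completes the proof. ∎

**7.2. Proof of Theorem 1.4.** Here we use the following special case of the criterion of Bourgade and Huang.

**Theorem 7.2** ([7, Theorem 1.9]). *Let $x_1,\dots,x_N$ be random real numbers, and let $\mathfrak s(\zeta):=\sum_i(x_i-\zeta)^{-1}+b$ with a real constant $b$. Suppose that for every $n$, uniformly for $\zeta_1,\dots,\zeta_n$ in compact subsets of $\mathbb C\setminus\mathbb R$,*
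$$
\mathbb E\Bigl[\bigl(1+\mathfrak s(\zeta_1)^2+\mathfrak s'(\zeta_1)\bigr)\prod_{j\ge2}\mathfrak s(\zeta_j)+2\sum_{j\ge2}\partial_{\zeta_j}\frac{\mathfrak s(\zeta_1)-\mathfrak s(\zeta_j)}{\zeta_1-\zeta_j}\prod_{l\ge2,\,l\ne j}\mathfrak s(\zeta_l)\Bigr]\longrightarrow0. \tag{7.1}
$$
*Then $\sum_i\delta_{x_i}$ converges in distribution, in the vague topology, to the $\mathrm{Sine}_1$ process of intensity $1/\pi$.*

We decrease $\kappa$ so that $\varrho(E)\ge\kappa$, and take $B=0$ and $L=\log N$. The assumption on $q$ ensures that, for every fixed $n$, the results of Section 6 apply and $\varepsilon_0\to0$. Put $\sigma:=\pi\varrho(E)$, so that $\sigma^2=1-E^2/4$, and define
$$
z_j:=E+\frac{\zeta_j}{N\sigma},\qquad\mathfrak s(\zeta_j):=\frac{s(z_j)+E/2}\sigma .
$$
This function has the form required in Theorem 7.2, with $x_i=N\sigma(\lambda_i-E)$.

Apply (6.1) with $z=z_1$ and $\Theta=\prod_{j\ge2}\mathfrak s(\zeta_j)$. Since $T_i=w_i$, the sums on its right-hand side are traces. Let $\Theta_j$ be the product $\Theta$ without its $j$-th factor. Using (6.2), we obtain
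$$
\mathbb E\Bigl[\Bigl(1+z_1s(z_1)+s(z_1)^2+\frac{s'(z_1)}N\Bigr)\Theta+\frac2{N^2\sigma}\sum_{j\ge2}\partial_{z_j}\frac{s(z_1)-s(z_j)}{z_1-z_j}\,\Theta_j\Bigr]=O(\varepsilon_0).
$$
Finally, $1+z_1s(z_1)+s(z_1)^2=\sigma^2(1+\mathfrak s(\zeta_1)^2)+O(L^C/N)$. Dividing by $\sigma^2$ gives (7.1), and the theorem follows. ∎

## References

[1] B. Adlam and Z. Che. Spectral statistics of sparse random graphs with a general degree distribution. arXiv:1509.03368.

[2] O. Ajanki, L. Erdős and T. Krüger. Quadratic vector equations on complex upper half-plane. *Mem. Amer. Math. Soc.* 261 (2019).

[3] O. Ajanki, L. Erdős and T. Krüger. Universality for general Wigner-type matrices. *Probab. Theory Related Fields* 169 (2017).

[4] R. Bauerschmidt, J. Huang, A. Knowles and H.-T. Yau. Bulk eigenvalue statistics for random regular graphs. *Ann. Probab.* 45 (2017).

[5] R. Bauerschmidt, A. Knowles and H.-T. Yau. Local semicircle law for random regular graphs. *Comm. Pure Appl. Math.* 70 (2017).

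[6] C. Bordenave and M. Lelarge. Resolvent of large random graphs. *Random Structures Algorithms* 37 (2010).

[7] P. Bourgade and J. Huang. Loop equations characterize random matrix statistics. arXiv:2607.07617.

[8] P. Bourgade and H.-T. Yau. The eigenvector moment flow and local quantum unique ergodicity. *Comm. Math. Phys.* 350 (2017).

[9] T. Buc-d'Alché and A. Knowles. Semilocalization for inhomogeneous random graphs. arXiv:2604.11682.

[10] C. J. Carstens, A. Berger and G. Strona. A unifying framework for fast randomization of ecological networks with fixed (node) degrees. arXiv:1609.05137.

[11] N. Cook. On the singularity of adjacency matrices for random regular digraphs. *Probab. Theory Related Fields* 167 (2017).

[12] V. H. de la Peña and S. J. Montgomery-Smith. Decoupling inequalities for the tail probabilities of multivariate U-statistics. *Ann. Probab.* 23 (1995).

[13] A. Dembo, E. Lubetzky and Y. Zhang. Empirical spectral distributions of sparse random graphs. arXiv:1610.05186.

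[14] L. Erdős, B. Schlein and H.-T. Yau. Semicircle law on short scales and delocalization of eigenvectors for Wigner random matrices. *Ann. Probab.* 37 (2009).

[15] P. Gao and Y. Ohapkin. Subgraph probability of random graphs with specified degrees and applications to chromatic number and connectivity. *Random Structures Algorithms* 62 (2023).

[16] Y. He. Spectral gap and edge universality of dense random regular graphs. *Comm. Math. Phys.* 405 (2024).

[17] Y. He, J. Huang and X. Wang. Bulk universality of random regular graphs. arXiv:2610.08127.

[18] J. Huang and H.-T. Yau. Spectrum of random $d$-regular graphs up to the edge. *Comm. Pure Appl. Math.* 77 (2024).

[19] B. Landon, P. Sosoe and H.-T. Yau. Fixed energy universality of Dyson Brownian motion. *Adv. Math.* 346 (2019).

[20] B. D. McKay. Asymptotics for symmetric 0-1 matrices with prescribed row sums. *Ars Combin.* 19A (1985).

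[21] OpenAI. GOE bulk universality for fixed-degree random regular graphs. Preprint, github.com/openai/math, 2026.

[22] M. Rudelson and R. Vershynin. Delocalization of eigenvectors of random matrices with independent entries. *Duke Math. J.* 164 (2015).

[23] G. Strona, D. Nappo, F. Boccacci, S. Fattorini and J. San-Miguel-Ayanz. A fast and unbiased procedure to randomize ecological binary matrices with fixed row and column totals. *Nat. Commun.* 5, 4114 (2014).
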